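\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newcommand\E{\mathbb E}
\newcommand\PP{\mathbb P}
\newcommand\FF{\mathbb F}
\newcommand\RR{\mathbb R}
\newcommand\one{\mathbf 1}
\newcommand\cB{\mathcal B}
\newcommand\cC{\mathcal C}
\newcommand\cE{\mathcal E}
\newcommand\cK{\mathcal K}
\newcommand\cL{\mathcal L}
\newcommand\cM{\mathcal M}
\newcommand\cP{\mathcal P}
\newcommand\cW{\mathcal W}
\newcommand\Po{\mathrm{Po}}
\newcommand\BP{\mathrm{BP}}
\newcommand\CP{\mathrm{CP}}
\newcommand\Cov{\mathrm{Cov}}
\newcommand\Var{\mathrm{Var}}
\newcommand\dd{\,\mathrm d}
\newcommand\eps{\varepsilon}
\newcommand\ar{\alpha_{\mathrm r}}

\begin{document}

\title{The core of a random solution and the exact rigidity threshold of random $k$-SAT}
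\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every sufficiently large $k$ we determine the exact clause density at which a uniformly random solution of a random $k$-SAT formula acquires a linear number of frozen variables. Below this density the core of the solution is empty. Above it, and up to within an additive constant of the satisfiability threshold, we find the asymptotic size of the core. We also show that the core agrees, up to $o(n)$ variables, with the set of variables that cannot be changed by steps of sublinear length. The threshold is the one predicted by the cavity method, and it is strictly smaller than that of the planted model. The proof rests on a generative model for a formula together with a random solution.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The rigidity problem}
Let $\sigma$ be a solution of a $k$-SAT formula. A variable \emph{supports} a clause if it provides the only true literal of that clause. Keep deleting variables that support no clause, together with all clauses in which they occur. The variables that survive form the \emph{core} of $\sigma$. This is the counterpart for formulas of the $k$-core of a graph, and it is the structure behind freezing. A variable is \emph{$\ell$-frozen} if it keeps its value along every sequence of solutions that starts at $\sigma$ and changes at most $\ell$ variables per step. Core variables are clearly $1$-frozen.

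The cavity method of statistical physics predicts that a uniformly random solution of a random constraint satisfaction problem acquires a linear number of frozen variables abruptly, at a density called the \emph{rigidity threshold} \cite{MRS,Sem,ZK}. (It is called the freezing threshold in \cite{Mol,MR}. Following \cite{BDSZ} we avoid that name, which is also used for the density beyond which \emph{all} solutions have frozen variables.) The exact threshold is known for linear equations \cite{AM,IKKM}. For large $k$ it was found by Molloy \cite{Mol} for graph $k$-colouring, and by Molloy and Restrepo \cite{MR} for a class of Boolean problems that are invariant under negating all variables, such as $k$-NAE-SAT.

Less is known about $k$-SAT itself. Achlioptas and Ricci-Tersenghi \cite{AR} proved that every solution has a linear number of $1$-frozen variables beyond density $(4/5+o_k(1))2^k\ln2$. Achlioptas and Coja-Oghlan \cite{AC} proved the upper bound $(1+o_k(1))2^k\ln k/k$ for typical solutions. The obstacle to an exact result is that \cite{AC,Mol,MR} pass through the \emph{planted model}, in which the solution is chosen first and the constraints afterwards. This is accurate if the number of solutions is typically within a factor $e^{o(n)}$ of its mean. In random $k$-SAT it falls short by an exponential factor at every positive density.

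Coja-Oghlan, Cooley, Kang and Skubch \cite{CCKS} studied the $k$-core of a random graph through a generative model built on Warning Propagation, and suggested that such models should be useful for random constraint satisfaction problems. Here we construct one for $k$-SAT and use it to find the rigidity threshold and the size of the core.

\subsection{The threshold}
Let $\Phi$ be a formula on $V=\{x_1,\dots,x_n\}$ with $\Po(\alpha n)$ clauses, drawn independently and uniformly from the $2^k\binom nk$ possible ones. Let $\sigma$ be a uniformly random solution of $\Phi$. We write
\[
d=k\alpha,\qquad \lambda=2^{-k}d,\qquad \bar\alpha=2^k\ln2-10,
\]
and we consider $\alpha\le\bar\alpha$. For large $k$ the formula is then satisfiable with high probability (w.h.p.). Put
\[
s(h)=\frac1{1+e^{-h}},\qquad u(h_1,\dots,h_{k-1})=-\ln\Big(1-\prod_{j=1}^{k-1}s(h_j)\Big).
\]
Given a probability measure $\pi$ on $\RR$, take independent $D,D'\sim\Po(d/2)$ and $h_{aj},h'_{aj}\sim\pi$, and let
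\begin{equation}\label{eqS}
S=\sum_{a\le D}u(h_{a1},\dots,h_{a,k-1}),\qquad S'=\sum_{a\le D'}u(h'_{a1},\dots,h'_{a,k-1}).
\end{equation}
The Belief Propagation operator maps $\pi$ to the law $\BP(\pi)$ of $S-S'$. By Lemma~\ref{lemLip} below, $\BP^t(\delta_0)$ converges to a symmetric fixed point. From now on $\pi=\pi_\alpha$ denotes this limit.

Let $\hat\pi$ be the probability measure with density $2s$ with respect to $\pi$. Let $\cM=\cM_\alpha$ be the set of measures $\nu=f\hat\pi$ with $0\le f\le1$, and write $|\nu|$ for the mass of $\nu$. Define $T=T_\alpha:\cM\to\cM$ by
\begin{equation}\label{eqT}
\int g\dd T\nu=\E\Big[2s(S-S')\,g(S-S')\Big(1-\prod_{a\le D}\Big(1-\prod_{j=1}^{k-1}s(h_{aj})f(h_{aj})\Big)\Big)\Big]
\end{equation}
for bounded measurable $g$. This is the cavity recursion for frozen variables \cite{MRS,Sem}, written for measures. One should think of $f(h)$ as the probability that a variable is frozen, given that the value it takes has log-odds $h$. Since $T$ is monotone, we may define
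\[
\phi(\alpha)=\lim_{t\to\infty}|T^t\hat\pi|,\qquad \ar=\inf\{\alpha\in(0,\bar\alpha]:\phi(\alpha)>0\}.
\]

\begin{theorem}\label{thmMain}
There is $k_0$ such that the following holds for all $k\ge k_0$ and $0<\alpha\le\bar\alpha$.
\begin{enumerate}
\item If $\alpha<\ar$, then w.h.p.\ the core of $\sigma$ is empty and only $o(n)$ variables are $1$-frozen.
\item If $\alpha>\ar$, then $\phi(\alpha)\ge(2k)^{-1/(k-2)}$, and w.h.p.\ the core of $\sigma$ has $\phi(\alpha)n+o(n)$ variables. Moreover, for any $1\le\ell=o(n)$, w.h.p.\ the core and the set of $\ell$-frozen variables differ in $o(n)$ elements.
\end{enumerate}
\end{theorem}

The satisfiable densities above $\bar\alpha$ form an interval of length less than $10$ \cite{DSS}, on which \cite{AR} applies. So $\ar$ divides the whole satisfiable range into an unfrozen and a frozen part. We do not compute $k_0$, and we make no claim about $\alpha=\ar$.

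In the planted model a variable supports $k\alpha/(2^k-1)$ clauses on average, and the core appears when this number passes
\[
\lambda_k=\min_{z>0}\frac z{(1-e^{-z})^{k-1}},
\]
see \cite{MR}. The next theorem shows that the resulting value is very close to $\ar$, but is not equal to it.

\begin{theorem}\label{thmExp}
We have $\displaystyle\ar=\frac{(2^k-1)\lambda_k}k-(1+o_k(1))\frac{\ln^2k}{2^k}$.
\end{theorem}

\subsection{Warning Propagation}
For $K\subseteq V$ let $\cW(K)$ be the set of variables that support a clause whose other $k-1$ variables lie in $K$. Given a set $J\subseteq V$ of \emph{seeds}, Warning Propagation computes the decreasing sequence
\[
K_0(J)=V\setminus J,\qquad K_{t+1}(J)=\cW(K_t(J))\setminus J.
\]
It reaches its limit $K_\infty(J)$ within $n$ rounds, and $K_\infty(\emptyset)$ is the core.

The size of $K_t(J)$ alone does not determine the next round. We also need to know how biased its variables are. Let $H(\tau)$ be the number of clauses violated by $\tau\in\{\pm1\}^n$. Set $\beta=n^{1/3}$ and
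\[
Z_\beta(\Phi)=\sum_\tau e^{-\beta H(\tau)},\qquad \mu_\Phi(\tau)=\frac{e^{-\beta H(\tau)}}{Z_\beta(\Phi)},\qquad h_\Phi(l)=\ln\frac{\mu_\Phi(l)}{\mu_\Phi(\neg l)},
\]
where $\mu_\Phi(l)$ is the probability that the literal $l$ is true. We will see that $\mu_\Phi$ is asymptotically the uniform distribution on solutions; a finite $\beta$ keeps the \emph{fields} $h_\Phi(l)$ finite. Let $l_x$ be the literal of $x$ that is true under $\sigma$. The \emph{profile} of $K\subseteq V$ is the measure
\[
\cL(K)=\frac1n\sum_{x\in K}\delta_{h_\Phi(l_x)}.
\]
To compare measures on $\RR$, let $\|g\|_{C^2}$ be the largest of the sup norms of $g,g',g''$. Let $\cB$ be the unit ball of this norm and put $\|\nu\|=\sup_{g\in\cB}|\int g\dd\nu|$. This norm metrises weak convergence of finite positive measures.

The following result says that $T$ describes Warning Propagation after any number of rounds, even if an adversary picks the seeds.

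\begin{theorem}\label{thmWP}
Let $k\ge k_0$, $0<\alpha\le\bar\alpha$ and $\delta_n\to0$. Then
\[
\max_{|J|\le\delta_nn}\ \max_{t\ge0}\ \min_{\nu\in\cM}\Big(\|\cL(K_t(J))-\nu\|+\|\cL(\cW(K_t(J)))-T\nu\|\Big)\to0\qquad\text{in probability.}
\]
\end{theorem}

\subsection{Techniques, outline and further related work}
The local structure of $(\Phi,\sigma)$ controls a bounded number of rounds, and so bounds the core from above. The difficulty is to exclude a slow avalanche that destroys the core later. This calls for independence, which the pair $(\Phi,\sigma)$ does not visibly have.

In Section~\ref{secForge} we regenerate the clauses at $\rho n$ variables independently, with weights that cancel the bias of planting. The resulting model is accurate up to a factor $e^{o(\rho)n}$, whereas deviations in it have probability $e^{-\Omega(\rho)n}$. For small $\rho$ the second effect wins. As the regenerated variables are a random sample, they reveal the behaviour of all the others. The idea of generating an instance from message types comes from \cite{CCKS}, and that of transferring exponentially unlikely events comes from \cite{AC}. The ranks in Section~\ref{secWP} play the role of the independent lifetimes of Janson and Luczak \cite{JL}. The sets of flipped variables in Lemma~\ref{lemSeeds} are related to the flippable sets of \cite{Mol,MR}.

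The construction needs Belief Propagation to be correct at the densities in question (Proposition~\ref{propBP}). The published results that we know of concern the Gibbs uniqueness regime \cite{Cetal} or high temperature \cite{Tal}, or else assume replica symmetry at positive temperature \cite{CMR}. We therefore include a proof. It is a cavity argument in the tradition of \cite{ASS,Tal}.

Section~\ref{secStrategy} derives Theorem~\ref{thmMain} from Theorem~\ref{thmWP} and two propositions. Sections~\ref{secWP}--\ref{secBP} contain the remaining proofs.

\subsection{Notation and preliminaries}
Throughout, $k$ is large and $\alpha\le\bar\alpha$, so that $\lambda\le k$. The symbols $o(1)$ and $o_k(1)$ refer to $n\to\infty$ and $k\to\infty$, respectively. In an $O(\cdot)$ term that depends only on $k$ and $\lambda$ the constant is absolute, and $\tilde O(\cdot)$ hides a polynomial in $k$. We write $Z(\Phi)$ for the number of solutions. The formula $\Phi-x$ arises by deleting $x$ and all clauses that contain it. Subformulas keep the same $\beta$.

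\begin{fact}\label{factU}
Fix $h_2,\dots,h_{k-1}$, let $p=\prod_{j\ge2}s(h_j)$, and view $u$ as a function of $h_1$. Then
\[
0\le u\le p\ln(1+e^{h_1}),\qquad \min\{u,1\}\le2p,\qquad |u''|\le u'\le p.
\]
Consequently, for every $g\in\cB$,
\begin{equation}\label{eqC2}
\|g(u)-g(0)\|_{C^2}\le4p,\qquad \|g(u)+g(-u)-2g(0)\|_{C^2}\le16p^2.
\end{equation}
\end{fact}
\begin{proof}
The first bound holds because $u$ is convex in $p$, and the second because $u\le-\ln(1-p)$. For the third, note that $u'=ps(1-s)/(1-ps)=s(h_1)-s(h_1+\ln(1-p))$, and that $s'=s(1-s)$ is a $1$-Lipschitz function of $s$. The chain rule now gives \eqref{eqC2}.
\end{proof}

For a finite measure $A$ on $\RR$ let $\CP(A)$ be the law of the sum of the points of a Poisson process with intensity $A$. Differentiating along the segment from $A$ to $A'$ gives
\begin{equation}\label{eqCP}
\|\CP(A)-\CP(A')\|\le\|A-A'\|_0,\qquad\text{where }\|A\|_0=\sup_{g\in\cB}\Big|\int(g-g(0))\dd A\Big|,
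\end{equation}
since averages of translates of $g\in\cB$ lie in $\cB$.

We use Hoeffding's inequality, with and without replacement \cite{Hoe}. We also use the Poisson Poincar\'e inequality \cite[Chapter~18]{LP}: if $\cC$ consists of $\Po(c)$ independent copies of a random element, and $C$ is a further copy, then every square integrable $F$ satisfies
\begin{equation}\label{eqPoin}
\Var\,F(\cC)\le c\,\E\big(F(\cC+C)-F(\cC)\big)^2.
\end{equation}

\section{Forging a formula and a solution}\label{secForge}

The planted model weights each formula by its number of solutions. When a new variable is attached to a formula, this number changes by a factor that Belief Propagation can predict. Our model plants a small share of the variables and divides by the predicted factors.

It is convenient to have finitely many types. For an integer $q\ge1$ choose a partition of $\RR$ into finitely many intervals, symmetric about $0$, such that no endpoint is an atom of $\pi$ and all intervals that meet $[-q,q]$ have length at most $1/q$. In each interval $I$ pick a point $b$ with $s(b)\pi(I)=\int_Is\dd\pi$, respecting the symmetry, and write $I=I_b$. Let $B$ be the set of these points, and let $[h]=b$ for $h\in I_b$. Then
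\begin{equation}\label{eqRound}
[-h]=-[h],\qquad \hat\pi(I_b)=2s(b)\pi(I_b).
\end{equation}
For small $\rho>0$ let $r=\lceil\rho n\rceil$ and $d^-=d(n-r)^{k-1}/((n-1)\cdots(n-k+1))$.

\medskip\noindent\textbf{Algorithm} \texttt{ForgeSAT}$(n,\alpha,\rho,q)$.
\begin{enumerate}
\item Choose a uniformly random set $N$ of $r$ \emph{new} variables, and call the others \emph{old}. Let $\Phi^-$ be the formula on the old variables formed by the clauses of a copy of $\Phi$ that avoid $N$. Let $\sigma^-$ be a uniformly random solution of $\Phi^-$, and abort if there is none. The \emph{label} of a literal $l$ of an old variable consists of its truth value and the number $b(l)=[h_{\Phi^-}(\neg l)]$.
\item A \emph{reference star} at a new variable $x$ consists of a uniformly random value of $x$ and, for each of the two literals of $x$, of $\Po(d^-/2)$ clauses containing that literal. The other $k-1$ positions of each clause, its \emph{slots}, hold independent uniformly random literals of old variables. Let $S_x$ be the sum of $u(b(l_1),\dots,b(l_{k-1}))$ over the clauses that contain the true literal of $x$, where $l_1,\dots,l_{k-1}$ occupy the slots. Define $S'_x$ likewise for the false literal. Put
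\[
w_x=\frac{2\cdot\one\{\text{all clauses of the star are satisfied}\}}{e^{-S_x}+e^{-S'_x}},
\]
and let $\bar w$ be the mean of $w_x$ given step (1).
\item Independently for each $x\in N$, draw a star whose law has density $w_x/\bar w$ with respect to the reference star.
\item Add the clauses with two or more new variables independently, with the same law as in $\Phi$. Output $N$, the formula and the assignment.
\end{enumerate}

Let $\FF$ be the law of the output. It may contain a few violated clauses, or clauses with a repeated variable, but the sets $K_t(J)$ still make sense. Let $\PP$ be the law of $(N,\Phi,\sigma)$, where $N$ is independent of $(\Phi,\sigma)$.

\begin{theorem}\label{thmForge}
Let $\eta>0$. If $q$ is large enough, $\rho$ is small enough in terms of $q$, and $n$ is large enough, then every event $\cE$ satisfies
\[
\PP[\cE]\le\eta+e^{\eta r}\,\FF[\cE].
\]
\end{theorem}

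\section{Proof strategy}\label{secStrategy}

We need two more ingredients. The first says that the fields are determined locally. Set $h^{(0)}_\Phi=0$, and for a literal $l$ of a variable $x$ let
\begin{equation}\label{eqBP}
h_\Phi^{(t+1)}(l)=\sum_{a\ni l}u_a-\sum_{a\ni\neg l}u_a,\qquad u_a=u\big(h^{(t)}_{\Phi-x}(\neg l_1),\dots,h^{(t)}_{\Phi-x}(\neg l_{k-1})\big),
\end{equation}
where $l_1,\dots,l_{k-1}$ are the other literals of the clause $a$. With $S,S'$ as in \eqref{eqS}, put $\chi(\alpha)=\E\ln(e^{-S}+e^{-S'})$.

\begin{proposition}\label{propBP}
For all sequences $\alpha=\alpha(n)\le\bar\alpha$ and $\beta=\Theta(n^{1/3})$ the following hold.
\begin{enumerate}
\item $Z(\Phi)/Z_\beta(\Phi)\to1$ and $n^{-1}(\ln Z_\beta(\Phi)-\E\ln Z_\beta(\Phi))\to0$ in probability.
\item $\lim_{t\to\infty}\limsup_{n\to\infty}\E(h_\Phi(x_1)-h^{(t)}_\Phi(x_1))^2=0$, uniformly in the sequences.
\item $\|\cL(V)-\hat\pi\|\to0$ in probability.
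\item $\E\ln Z_\beta(\Phi)-\E\ln Z_\beta(\Phi-x_1)=\chi(\alpha)+o(1)$.
\end{enumerate}
\end{proposition}

The second ingredient concerns $T$. Call $\nu\in\cM$ a \emph{supersolution} if $T\nu\le\nu$. By monotonicity, every measure between $T\nu$ and $\nu$ is then a supersolution too. Hence
\begin{equation}\label{eqBetween}
\text{if $T\nu\le\nu$, then every number in $[\,|T\nu|,|\nu|\,]$ is the mass of a supersolution.}
\end{equation}

\begin{proposition}\label{propGap}
The map $T$ is continuous on the compact set $\cM$. If $\alpha>\ar$, then $\phi(\alpha)\ge(2k)^{-1/(k-2)}$, and there is $y_1<\phi(\alpha)$ such that no supersolution has mass in $[y_1,\phi(\alpha))$.
\end{proposition}

The seeds in Theorem~\ref{thmWP} allow us to pass from cores to frozen variables.

\begin{lemma}\label{lemSeeds}
For any $\ell=o(n)$ there is $\delta_n\to0$ such that w.h.p.\ there is a set $J$ of size at most $\delta_nn$ for which all variables in $K_\infty(J)$ are $\ell$-frozen.
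\end{lemma}
\begin{proof}
It suffices to achieve $|J|\le3\eps n$ w.h.p.\ for each fixed $\eps>0$. The number of clauses with at least two variables in a given $i$-set is Poisson with mean at most $\alpha k^2i^2/n$. So the probability that it exceeds $(1+\eps)i$ for some set of size $i\le\ell$ is at most $\sum_{i\le\ell}O((i/n)^\eps)^i=o(1)$. Also, w.h.p.\ the variable--clause incidence graph has at most $\eps n$ cycles through at most $1/\eps$ variables. Assume that both of these likely events occur.

Take a walk $\sigma=\tau_0,\tau_1,\dots$ with steps of size at most $\ell$ that visits all solutions reachable by such steps. Let $D_j$ be the set of variables that differ from $\sigma$ for the first time in $\tau_j$, so that $|D_j|\le\ell$. If $x\in D_j$ supports a clause under $\sigma$, then that clause contains another variable from $D_1\cup\dots\cup D_j$, because $\tau_j$ satisfies it. For each such clause that avoids $D_1\cup\dots\cup D_{j-1}$, draw one arc from $x$ to another of its variables in $D_j$.

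Delete sinks from $D_j$ for as long as possible, and let $D'_j$ be what remains. It contains all directed cycles of $D_j$, has minimum out-degree at least one, and spans at most $(1+\eps)|D'_j|$ arcs. Put its vertices of out-degree at least two into $J$; there are at most $\eps|D'_j|$ of them. The directed cycles that avoid these vertices are disjoint. Put one vertex from each into $J$. Treating long and short cycles separately and summing over $j$, we get $|J|\le3\eps n$.

Suppose that $K_\infty(J)$ meets some $D_j$, and take the least such $j$. Every $x\in K_\infty(J)\cap D_j$ supports a clause inside $K_\infty(J)$, and so has an arc into $K_\infty(J)\cap D_j$. This produces a directed cycle that avoids $J$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmMain}]
By Proposition~\ref{propBP}(3), Theorem~\ref{thmWP} and the continuity of $T$, we have $\cL(K_t(\emptyset))\to T^t\hat\pi$ in probability for each fixed $t$. The core lies in $K_t(\emptyset)$, so it has at most $\phi(\alpha)n+o(n)$ variables w.h.p.

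Suppose that $x\notin K_t(\emptyset)$ and that the neighbourhood of $x$ of radius $2t$ in the incidence graph is a tree. Then $x$ is not $1$-frozen. Indeed, each clause supported by $x$ contains another variable outside $K_{t-1}(\emptyset)$, whose literal in that clause is false. By induction we can flip these variables, using single flips within their disjoint subtrees. After that we can flip $x$. Hence w.h.p.\ all but $o(n)$ of the $1$-frozen variables lie in $K_t(\emptyset)$.

Let $\alpha<\ar$, so that $\phi(\alpha)=0$. It remains to exclude small cores. A core with $i$ variables spans at least $i$ clauses. The expected number of such $i$-sets is at most $(e^2\alpha(i/n)^{k-2})^i$. For small $c>0$ the sum over $1\le i\le cn$ is $o(1)$. This proves (1).

Let $\alpha>\ar$, $y\in(y_1,\phi(\alpha))$ and $\delta_n\to0$. We claim that w.h.p.\ $|K_\infty(J)|\ge yn$ for all $J$ with $|J|\le\delta_nn$. If not, then for infinitely many $n$ there is an outcome for which the quantity in Theorem~\ref{thmWP} is $o(1)$ and $|K_t(J)|\ge yn>|K_{t+1}(J)|$ for some $J$ and $t$. Along a subsequence, $\cL(K_t(J))\to\nu\in\cM$ and $\cL(K_{t+1}(J))\to T\nu$. Thus $T\nu\le\nu$ and $|T\nu|\le y\le|\nu|$. By \eqref{eqBetween} this contradicts Proposition~\ref{propGap}.

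Now take $J$ from Lemma~\ref{lemSeeds}. Both the core and the set of $\ell$-frozen variables contain $K_\infty(J)$, and both lie in $K_t(\emptyset)$ up to $o(n)$ variables. Letting $y\uparrow\phi(\alpha)$ and $t\to\infty$ proves (2).
\end{proof}

\section{Proof of Theorems~\ref{thmForge} and~\ref{thmWP}}\label{secWP}

All quantities from Section~\ref{secForge} are defined under $\PP$ as well: $\Phi^-$ and $\sigma^-$ are the restrictions to the old variables, and the star of $x$ consists of the clauses whose only new variable is $x$. We write $X\approx Y$ if
\[
\lim_{q\to\infty}\limsup_{\rho\to0}\limsup_{n\to\infty}\PP[|X-Y|>\eps]=0\qquad\text{for all }\eps>0.
\]
For $b\in B$ let $V_b$ be the set of old variables $v$ with $[h_{\Phi^-}(l_v)]=b$.

\begin{lemma}\label{lemStab}
We have
\[
\frac1n\sum_{v\notin N}\min\{1,|h_\Phi(l_v)-[h_{\Phi^-}(l_v)]|\}\approx0,\qquad
\frac1r\sum_{x\in N}\min\{1,|h_\Phi(l_x)-(S_x-S'_x)|\}\approx0.
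\]
Moreover, for fixed $q$ we have $|V_b|/n\to\hat\pi(I_b)$ in $\PP$-probability as $n\to\infty$ and then $\rho\to0$.
\end{lemma}
\begin{proof}
Negating a literal negates its field, so the two sums do not depend on $\sigma$. Fix $t$. With probability $1-O(\rho)$, no other new variable lies within distance $2t+2$ of a given variable in the incidence graph. If this holds for an old variable $v$, then $h^{(t)}_\Phi(v)=h^{(t)}_{\Phi^-}(v)$. If it holds for a new variable $x$, then \eqref{eqBP} is valid with $\Phi^-$ in place of $\Phi-x$.

Now $\Phi^-$ is a random formula of density at most $\alpha$, and given $\Phi^-$ the literal in any slot is uniform. Apply Proposition~\ref{propBP}(2) to $\Phi$ and $\Phi^-$, recall that $u$ is $1$-Lipschitz in each argument, and let $t\to\infty$. This shows that the two averages, taken without rounding, vanish as $n\to\infty$ and then $\rho\to0$. By Proposition~\ref{propBP}(3), the empirical law of the $h_{\Phi^-}(l_v)$ therefore tends to $\hat\pi$ in this limit. This gives the last assertion. It also shows that the fields are tight, so the effect of rounding vanishes as $q\to\infty$.
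\end{proof}

For $f:B\to[0,1]$ let $\nu_f=f([\,\cdot\,])\hat\pi\in\cM$. For the star at $x$ put
\[
Y_f=1-\prod_{a}\Big(1-\prod_{l}f(b(l))\Big),
\]
where $a$ runs over the clauses of the star that $x$ supports and $l$ over the slots of $a$. For $g\in\cB$ let $E(g,f)$ be the mean of $g(S_x-S'_x)Y_f$ under $\FF$, given step (1). Like $\bar w$, this is a function of $(N,\Phi^-,\sigma^-)$.

\begin{lemma}\label{lemStar}
We have $\bar w\approx1$, and $\sup_f|E(g,f)-\int g\dd T\nu_f|\approx0$ for every $g\in\cB$.
\end{lemma}
\begin{proof}
A slot of a reference star has label $(\text{false},b)$ with probability $|V_b|/(2(n-r))$, and label $(\text{true},b)$ with probability $|V_{-b}|/(2(n-r))$. For fixed $q$, the weight $w_x$ is at most exponential in the number of clauses. So the mean of $w_xY$ is continuous in these probabilities and in $d^-$, uniformly over all functions $|Y|\le1$ of the labels.

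By Lemma~\ref{lemStab} and \eqref{eqRound}, we may therefore assume that $d^-=d$, that the numbers in the labels are $[h_{aj}]$ and $[h'_{aj}]$ with $h_{aj},h'_{aj}$ as in \eqref{eqS}, and that a slot with number $b$ is false with probability $s(b)$, independently. Condition on the numbers. The clauses that contain the false literal of $x$ are all satisfied with probability $e^{-S'_x}$. So $w_x$ has conditional mean $2s(S_x-S'_x)$, which averages to $1$ by symmetry. Independently of $w_x$, the variable $Y_f$ has conditional mean
\[
1-\prod_{a\le D}\Big(1-\prod_js([h_{aj}])f([h_{aj}])\Big).
\]
Thus the mean of $w_xg(S_x-S'_x)Y_f$ is the right hand side of \eqref{eqT} for $\nu_f$, with all fields rounded. By bounded convergence the two differ by an amount that tends to $0$ as $q\to\infty$, uniformly in $f$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmForge}]
Let $p_0$ be the probability that $r$ reference stars contain no clause with a repeated variable. It is bounded away from $0$. By the choice of $d^-$, given this event their clauses are distributed as in $\Phi$. Given the formula, $\PP$ assigns probability $1/Z(\Phi)$ to each solution, whereas step (1) and the reference stars assign it probability $2^{-r}/Z(\Phi^-)$. Hence, on the support of $\PP$,
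\begin{equation}\label{eqDens}
\frac{\mathrm d\PP}{\mathrm d\FF}=\frac{\bar w^{\,r}}{p_0}\cdot\frac{Z(\Phi^-)}{Z(\Phi)}\prod_{x\in N}\big(e^{-S_x}+e^{-S'_x}\big).
\end{equation}
Remove the new variables one at a time and apply Proposition~\ref{propBP}(1) and (4). Since $\chi$ is continuous by Lemma~\ref{lemLip}, we get $r^{-1}\ln(Z(\Phi)/Z(\Phi^-))\approx\chi(\alpha)$.

The terms $\ln(e^{-S_x}+e^{-S'_x})$ do not depend on $\sigma$. Under $\PP$ they are therefore independent and identically distributed given $\Phi^-$, with bounded variance for fixed $q$. By Lemma~\ref{lemStab}, as $n\to\infty$ and then $\rho\to0$, their average tends to the analogue of $\chi(\alpha)$ with rounded fields. The terms are at most $\ln2$, so by Fatou's lemma this limit is at most $\chi(\alpha)+\eta/2$ for large $q$.

Finally, $\bar w\approx1$. So \eqref{eqDens} is at most $e^{\eta r}$ outside an event of $\PP$-probability $\eta$.
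\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmWP}]
For $K\subseteq V$ let $f_K(b)=|K\cap V_b|/|V_b|$, with $0/0=0$. Lemma~\ref{lemStab} gives
\begin{equation}\label{eqIn}
\max_{K\subseteq V}\|\cL(K)-\nu_{f_K}\|\approx0.
\end{equation}
In what follows $K$ ranges over the sets $K_t(J)$ with $|J|\le\delta_nn$. There are $e^{o(n)}$ of them. Fix $g\in\cB$ and let
\[
A(K)=\frac1r\sum_{x\in N}g(S_x-S'_x)\,\one\{\text{$x$ supports a clause of its star with all slots in $K$}\}.
\]

Under $\PP$ the set $N$ is independent of $(\Phi,\sigma)$. By Hoeffding's inequality and a union bound, w.h.p.\ the averages of $g(h_\Phi(l_x))\one\{x\in\cW(K)\}$ over $N$ and over $V$ differ by $o(1)$ for all $K$. The expected fraction of new variables that share a clause with another one is $O(\rho)$. Together with Lemma~\ref{lemStab} this yields
\begin{equation}\label{eqSample}
\max_K\Big|A(K)-\int g\dd\cL(\cW(K))\Big|\approx0.
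\end{equation}

We now study $A(K)$ under $\FF$, given step (1). Call a slot \emph{hidden} if its clause is supported by the centre of its star. Condition on all labels, and on everything else except the variables in the hidden slots. The weights depend only on the labels. So the hidden slots hold independent variables, and one with number $b$ is uniform on $V_b$.

Fix $J$. List the variables in the order $J$, $K_0(J)\setminus K_1(J)$, $K_1(J)\setminus K_2(J)$, \dots, $K_\infty(J)$, sorting each group by index. The \emph{rank} of a hidden slot with number $b$ is the position of its variable among the members of $V_b$ in this list. We claim that the ranks determine the contents of the hidden slots. Indeed, once $K_t(J)$ is known, the ranks tell us which hidden slots lie in $K_t(J)$, and this determines $K_{t+1}(J)$. So we can rebuild the list, and then read off the contents. The map from contents to ranks is thus an injection between two finite sets of equal size. It follows that the ranks are independent and uniform.

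Hence, given step (1), the stars described by their labels and ranks are independent and identically distributed. Consider $f$ such that all $f(b)|V_b|$ are integers. Given its labels, a star has with probability $Y_f$ a supported clause in which each slot is among the last $f(b)|V_b|$ ranks for its number $b$. For $f=f_{K_t(J)}$ this is the event in the definition of $A(K_t(J))$. Apply Hoeffding's inequality for each $J$ and each of the at most $(n+1)^{|B|}$ choices of $f$. We obtain
\[
\FF\Big[\max_K|A(K)-E(g,f_K)|>\eps\Big]\le\exp(-\eps^2r/2+o(n)).
\]
The rate $\eps^2/2$ depends on neither $q$ nor $\rho$. So Theorem~\ref{thmForge}, with arbitrarily small $\eta<\eps^2/2$, gives $\max_K|A(K)-E(g,f_K)|\approx0$. By \eqref{eqSample} and Lemma~\ref{lemStar},
\[
\max_K\Big|\int g\dd\cL(\cW(K))-\int g\dd T\nu_{f_K}\Big|\approx0.
\]
These measures are dominated by $\cL(V)$ or by $\hat\pi$, so they are uniformly tight. By the Arzel\`a--Ascoli theorem, finitely many $g$ then determine the norm to any given accuracy. Thus $\max_K\|\cL(\cW(K))-T\nu_{f_K}\|\approx0$. Combined with \eqref{eqIn}, this proves the theorem, whose statement involves neither $q$ nor $\rho$.
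\end{proof}

\section{Proof of Proposition~\ref{propGap} and Theorem~\ref{thmExp}}\label{secFix}

\subsection{Contraction}
Let $\cP$ be the compact set of symmetric probability measures on $\RR$ with second moment at most $1/10$. Since $2s(h)=1+\tanh(h/2)$, each of them gives $s^2$ a mean of at most $0.26$. Put $\theta=0.6^k$.

Let $U=u(h_1,\dots,h_{k-1})$ with independent $h_j\sim\pi$. Let $\Lambda$ be $d/2$ times the sum of the laws of $U$ and $-U$, so that $\BP(\pi)=\CP(\Lambda)$. For $\nu=f\hat\pi\in\cM$ let $\Gamma_\nu$ be the image of $\lambda\nu^{\otimes(k-1)}$ under $u$, and set
\[
\gamma=|\Gamma_\nu|=\lambda|\nu|^{k-1},\qquad\omega_\nu=\CP(\Lambda-\Gamma_\nu).
\]
Mark the $a$th term of $S$ with probability $\prod_js(h_{aj})f(h_{aj})$. The marked terms form a Poisson process with intensity $\Gamma_\nu\le\Lambda$, independent of all other terms. So \eqref{eqT} reads
\begin{equation}\label{eqT2}
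T\nu=\hat\pi-e^{-\gamma}\,2s\,\omega_\nu.
\end{equation}

\begin{lemma}\label{lemLip}
The operator $\BP$ maps $\cP$ into itself and contracts distances by a factor of at least two. Its fixed point $\pi_\alpha$ and $\chi(\alpha)$ are continuous in $\alpha$. For $\nu\in\cM_\alpha$ and $\nu'\in\cM_{\alpha'}$,
\begin{equation}\label{eqLip}
\int h^2\dd\omega_\nu\le\theta,\qquad\|2s\,\omega_\nu-2s\,\omega'_{\nu'}\|\le\theta\big(\|\nu-\nu'\|+|\lambda-\lambda'|\big),
\end{equation}
where primes refer to $\alpha'$. In particular, $\|\hat\pi-\hat\pi'\|\le\theta|\lambda-\lambda'|$ and $T$ is continuous.
\end{lemma}
\begin{proof}
First let $\pi,\pi'\in\cP$ be arbitrary. By Fact~\ref{factU}, the second moment of $\BP(\pi)$ is
\[
\int h^2\dd\Lambda=d\,\E U^2\le2d\cdot0.26^{k-2}=\tilde O(0.52^k).
\]
Change the laws of the arguments of $u$ from $\pi$ to $\pi'$ one at a time, and use the second bound in \eqref{eqC2}. This gives
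\[
\|\Lambda-\Lambda'\|_0\le8\cdot0.26^{k-2}\big(dk\|\pi-\pi'\|+|d-d'|\big)=\tilde O(0.52^k)\big(\|\pi-\pi'\|+|\lambda-\lambda'|\big).
\]
By \eqref{eqCP}, $\BP$ is a contraction, and at the fixed points $\|\pi-\pi'\|\le\|\Lambda-\Lambda'\|_0=\tilde O(0.52^k)|\lambda-\lambda'|$. As $\E S^2$ is bounded, $\chi$ is continuous.

Since $\int s\dd\nu\le\int2s^2\dd\pi\le0.52$, the first bound in \eqref{eqC2} gives in the same way
\[
\|\Gamma_\nu-\Gamma'_{\nu'}\|_0\le4\cdot0.52^{k-2}\big(\lambda k\|\nu-\nu'\|+|\lambda-\lambda'|\big).
\]
The second claim in \eqref{eqLip} now follows from \eqref{eqCP} and $\|2sg\|_{C^2}\le4\|g\|_{C^2}$. For the first, note that $\omega_\nu$ has variance at most $\int h^2\dd\Lambda$ and squared mean $(\int h\dd\Gamma_\nu)^2\le k\int h^2\dd\Lambda$. The bound on $\hat\pi-\hat\pi'$ is the case $\nu=\nu'=0$.
\end{proof}

By \eqref{eqT} we have $|T\nu|\le2\lambda|\nu|^{k-1}$. By \eqref{eqT2} and \eqref{eqLip} we have $1-|T\nu|\ge e^{-\gamma}/2$. So a non-zero fixed point $\nu$ satisfies
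\begin{equation}\label{eqBig}
|\nu|^{k-2}\ge\frac1{2\lambda}\ge\frac1{2k},\qquad\text{and hence}\qquad|\nu|=1-o_k(1),\quad\gamma\ge3.
\end{equation}
The measure $\nu^*=\lim_tT^t\hat\pi$ is the largest fixed point, and its mass is $\phi(\alpha)$.

\subsection{Supersolutions}
The law $\pi_\alpha$ changes with $\alpha$, so it is not obvious that $\phi$ stays positive as $\alpha$ grows. The next lemma settles this.

\begin{lemma}\label{lemOne}
Let $\alpha_0<\alpha$ with $y_0=\phi(\alpha_0)>0$, and put $y_1=y_0(\alpha_0/\alpha)^{1/(k-1)}$. Then $T_\alpha$ has no supersolution of mass $y_1$, and $\phi(\alpha)>y_1$.
\end{lemma}
\begin{proof}
Suppose that $\nu$ is such a supersolution. Let $\nu_0$ be the largest fixed point at $\alpha_0$, and put $\delta=\lambda-\lambda_0$ and $X=\|T\nu-\nu_0\|$. The choice of $y_1$ gives $\nu$ and $\nu_0$ the same value of $\gamma$. So \eqref{eqT2} and Lemma~\ref{lemLip} yield
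\[
X\le\theta(\|\nu-\nu_0\|+2\delta)\le\theta(X+\|\nu-T\nu\|+2\delta).
\]
On the other hand, the norm of a positive measure is its mass, whence
\[
X\ge y_0-|T\nu|=\|\nu-T\nu\|+y_0-y_1\ge\|\nu-T\nu\|+\frac\delta{2k^2}.
\]
Thus $0<X\le\theta(2+4k^2)X$, which is false for large $k$. All the measures $T^t\hat\pi$ and their limit are supersolutions, so \eqref{eqBetween} implies $\phi(\alpha)>y_1$.
\end{proof}

To extend this from one mass to an interval we use a concavity property of $T$.

\begin{lemma}\label{lemThree}
There are no three distinct measures $\nu_1\le\nu_2\le\nu_3$ in $\cM$ such that $\lambda|\nu_1|^{k-1}\ge3$, $T\nu_1\ge\nu_1$, $T\nu_2=\nu_2$ and $T\nu_3=\nu_3$.
\end{lemma}
\begin{proof}
Suppose otherwise. Every $\nu\in\cM$ with $\nu\ge\nu_1$ has $\gamma\ge3$ and $y=|\nu|\ge0.9$. In particular, $s$ has mean at most $0.6$ under $\nu/y$. We can differentiate the identity $e^{-\gamma}\omega_\nu=\pi*\sum_{j\geq 0}(-\Gamma_\nu)^{*j}/j!$ in total variation norm. It shows that the derivative of $\nu\mapsto\int g\dd T\nu$ in a direction $\zeta$ equals $\int L_\nu g\dd\zeta$, where
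\[
L_\nu g(h_1)=\lambda(k-1)e^{-\gamma}\int(2sg)\big(h+u(h_1,\dots,h_{k-1})\big)\,\omega_\nu(\mathrm dh)\,\nu(\mathrm dh_2)\cdots\nu(\mathrm dh_{k-1}).
\]
Let $\cK$ be the convex cone of positive functions $g$ with $\|g\|_{C^2}\le2\inf g$. Take $g\in\cK$ with $\inf g=1$. The function $G(z)=\int(2sg)(h+z)\,\omega_\nu(\mathrm dh)$ satisfies $\|G\|_{C^2}\le8$ and $G(0)\ge1/2$. By \eqref{eqC2}, $L_\nu g$ is a positive multiple of a function within $C^2$-distance $32\cdot0.6^{k-2}$ of the constant $G(0)$. So $L_\nu$ maps $\cK$ into itself.

The derivative of $\nu\mapsto L_\nu g(h_1)$ in a direction $\zeta\ge0$ is
\[
\lambda(k-1)e^{-\gamma}y^{k-3}|\zeta|\,\big((k-2)E_1-(k-1)\gamma E_2\big).
\]
Here $E_1$ and $E_2$ are the means of $2sg$ at $h+u_1$ and at $h+u_2+u_3$, where $h\sim\omega_\nu$ and each $u_i$ is a value of $u$ with at least $k-3$ arguments drawn independently from $\nu/y$. By Fact~\ref{factU}, $\E\min\{u_i,1\}\le2\cdot0.6^{k-3}$. With \eqref{eqLip} we get $E_1\le2+o_k(1)$ and $E_2\ge1-o_k(1)$. As $\gamma\ge3$, the derivative is at most $-c|\zeta|$ for some $c=c(k)>0$.

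Let $M$ and $M'$ be the averages of $L_\nu$ over the segments $[\nu_2,\nu_3]$ and $[\nu_1,\nu_2]$, respectively. Comparing corresponding points of the two segments, we find $c'>0$ such that $M'g\ge(1+c')Mg$ for all $g\in\cK$. By induction, $(M')^t1\ge(1+c')^tM^t1$. Moreover, for $g\ge0$,
\[
\int Mg\dd(\nu_3-\nu_2)=\int g\dd(\nu_3-\nu_2),\qquad\int M'g\dd(\nu_2-\nu_1)\le\int g\dd(\nu_2-\nu_1).
\]
The first relation and $M^t1\in\cK$ give $M^t1\ge1/2$. Hence $\inf(M')^t1\to\infty$, which contradicts the second.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propGap}]
Let $\alpha>\ar$ and choose $\alpha_0<\alpha$ with $\phi(\alpha_0)>0$. Take $y_1$ from Lemma~\ref{lemOne}. By \eqref{eqBig} we have the stated bound on $\phi(\alpha)$, and also $\lambda y_1^{k-1}\ge3$.

Suppose that $\nu$ is a supersolution with $y_1\le|\nu|<\phi(\alpha)$. For $0<c\le1$ the sequence $(cT)^t\nu$ decreases to a fixed point $\nu^{(c)}$ of $cT$. We have $\nu^{(c)}\le c\nu^{(1)}$ and $\nu^{(1)}\le\nu^*$, with $\nu^{(1)}\ne\nu^*$. Lemma~\ref{lemThree} therefore shows that $|\nu^{(c)}|<y_1$ for $c<1$. Interpolating between two consecutive terms of the sequence, we obtain a measure $\tilde\nu$ of mass $y_1$ with $cT\tilde\nu\le\tilde\nu$. A limit point of these measures as $c\uparrow1$ contradicts Lemma~\ref{lemOne}.
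\end{proof}

\subsection{Proof of Theorem~\ref{thmExp}}
By Lemma~\ref{lemOne} it suffices to consider $1\le\lambda\le2\ln k$. Write $\xi=2^{-k}$. Apply the first bound of Fact~\ref{factU} to each of the first $i$ arguments, where $i\le4$. This gives
\[
U^i\le\prod_{j\le i}\ln(1+e^{h_j})\prod_{j>i}s(h_j)^i.
\]
By symmetry $\int s^i\dd\pi=2^{-i}(1+O(\theta))$, so $\E U^i=O(\xi^i)$. The product $P=\prod_js(h_j)=1-e^{-U}$ satisfies $0\le U-P\le U^2/2$. It follows that $\E U^2=(4+o_k(1))\xi^2$ and that $\int h^i\dd\Gamma_\nu\le d\,\E[PU^i]=O(\lambda\xi^i)$ for $i=1,2$.

Thus $\omega_\nu$ has mean $O(\lambda\xi)$, and its $i$th cumulant is $O(\lambda\xi^{i-1})$ for $i=2,3,4$. Its second moment is therefore $O(\lambda\xi)$, and its third and fourth moments are $O(\lambda^2\xi^2)$. Since $2s(h)=1+h/2-h^3/24+O(h^4)$,
\begin{equation}\label{eqE1}
\int2s\dd\omega_\nu=1-\frac12\int(1-e^{-h})\dd\Gamma_\nu+O(\lambda^2\xi^2)=\exp\Big(-\lambda\xi\Big(\int2s\dd\nu\Big)^{k-1}+O(\lambda^2\xi^2)\Big).
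\end{equation}
The same estimates give
\[
\int(2s-1)\dd\hat\pi=\int(2s-1)^2\dd\pi=(1+o_k(1))\lambda\xi,\qquad\int(2s-1)2s\dd\omega_\nu=O(\lambda\xi).
\]
Suppose that $\nu$ equals $\hat\pi$ or lies in the image of $T$, and that $y=|\nu|$ satisfies $y^{k-1}\ge k^{-1/2}$. If $\nu=T\nu'$, then the factor $e^{-\gamma}$ in \eqref{eqT2} for $\nu'$ is at most $2(1-y)=o_k(1)$. So in either case $\int2s\dd\nu=y(1+(1+o_k(1))\lambda\xi)$. Inserting this into \eqref{eqE1} and \eqref{eqT2}, we obtain, uniformly in $\nu$,
\begin{equation}\label{eqE2}
|T\nu|=1-\exp(-\tilde\lambda y^{k-1})\qquad\text{with}\qquad\tilde\lambda=\lambda\big(1+\xi+(1+o_k(1))k\lambda\xi^2\big).
\end{equation}

If $\phi(\alpha)>0$, then \eqref{eqE2} applies to $\nu^*$ by \eqref{eqBig}. Taking $z=\tilde\lambda y^{k-1}$ in the definition of $\lambda_k$ shows that $\tilde\lambda\ge\lambda_k$.

Conversely, the minimiser $z$ in that definition solves $e^z-1=(k-1)z$, so both $z$ and $\lambda_k$ are $(1+o_k(1))\ln k$. Put $y_*=1-e^{-z}$, so that $y_*^{k-1}=z/\lambda_k=1-o_k(1)$. If the lower bound for $\tilde\lambda$ in \eqref{eqE2} is at least $\lambda_k$, then $|T^t\hat\pi|\ge y_*$ for all $t$ by induction.

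Hence the threshold value of $\lambda$ is $\lambda_k(1-\xi-(1+o_k(1))k\lambda_k\xi^2)$. Multiplying by $2^k/k$ completes the proof.\qed

\section{Proof of Proposition~\ref{propBP}}\label{secBP}

We first show that a crude bound on overlaps forces correlations to vanish. We then establish that bound by a continuity argument in $\alpha$.

For $a,b\in\RR^n$ write $\langle a,b\rangle=n^{-1}\sum_ia_ib_i$ and $|a|^2=\langle a,a\rangle$. Given a probability measure $\mu$ on $\{\pm1\}^n$, let $\tau,\tau'$ be independent samples from it. Let $R=\langle\tau,\tau'\rangle$, let $m=m(\mu)$ be the mean vector, and put
\[
\Delta(\mu)=n^{-2}\sum_{i,j}\Cov_\mu(\tau_i,\tau_j)^2.
\]
Set $\varrho=k^{-3}$. Call $\mu$ \emph{spread} if $\mu^{\otimes2}(|R|>\varrho)\le n^{-10}$, and call a literal $l$ \emph{heavy} if $\mu(l)\le1/4$. Let $l_1,l_2,\dots$ be independent uniformly random literals, and let $F_i$ be the set of assignments under which $l_1,\dots,l_i$ are all false. The law of a clause on distinct variables is at most $1+o(1)$ times that of a clause of independent literals. We may therefore use the latter in upper bounds on non-negative quantities.

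\subsection{Decorrelation}

\begin{lemma}\label{lemSpread}
If $\mu$ is spread, then $|m|^2\le2\varrho$, the fraction of heavy literals is at most $4\varrho$, and for $0\le i\le k$,
\[
\E\mu(F_i)^2\le1.1\cdot4^{-i},\qquad\E|\Cov_\mu(\tau,\one_{F_i})|^2\le3k4^{-i}\Delta(\mu)+o(1).
\]
\end{lemma}
\begin{proof}
The first two claims follow from $|m|^2=\mu^{\otimes2}(R)$. A random literal is false under both $\tau$ and $\tau'$ with probability $(1+R)/4$. This gives the third claim. With $\dot R=\langle\tau-m,\tau'-m\rangle$, it also gives
\[
\E|\Cov_\mu(\tau,\one_{F_i})|^2=4^{-i}\mu^{\otimes2}\big(\dot R\,(1+R)^i\big).
\]
At a cost of $o(1)$, replace $(1+R)^i$ by $f(R)$, where $f$ is continuously differentiable, equals $(1+x)^i$ on $[-\varrho,\varrho]$ and is affine on either side. Then $|f'|\le2k$ and $f'$ is $2k^2$-Lipschitz. Write $R=Q+a+a'+\dot R$ with $Q=|m|^2$, $a=\langle\tau-m,m\rangle$ and $a'=\langle\tau'-m,m\rangle$. We have
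\[
|f(R)-f(Q+a)-f(Q+a')+f(Q)|\le2k|\dot R|+2k^2|aa'|.
\]
The variable $\dot R$ is orthogonal to every function of a single sample, and $\mu^{\otimes2}(\dot R^2)=\Delta$. Cauchy--Schwarz gives $\mu(a^2)\le Q\sqrt\Delta$. Hence $\mu^{\otimes2}(\dot Rf(R))\le(2k+2k^2Q)\Delta\le3k\Delta$.
\end{proof}

The \emph{cost} of the clause $l_1\vee\dots\vee l_i$ is $X=-\ln\mu(\exp(-\beta\one_{F_i}))\in[0,\beta]$. Let $h(l)=\ln(\mu(l)/\mu(\neg l))$. Since $X\le-\ln(1-\mu(F_i))$,
\begin{equation}\label{eqCost}
X\le\mu(F_i)+2\mu(F_i)^2\ \text{ unless all $l_j$ are heavy},\qquad X\le2|h(l_j)|\ \text{ if $l_j$ is heavy}.
\end{equation}
Call $\alpha$ \emph{tame} if $\mu_\Phi^{\otimes2}(|R|>\varrho)\le e^{-\sqrt n}$ with probability at least $1-n^{-10}$.

\begin{lemma}\label{lemRS}
Uniformly over tame $\alpha\le\bar\alpha$ we have $\E h_\Phi(x_1)^4=O(k^2)$ and $\E\Delta(\mu_\Phi)=o(1)$.
\end{lemma}
\begin{proof}
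For $j\le\ln^2n$ let $\mu_j$ be $\mu_\Phi$ conditioned on $x_1,\dots,x_j$ being true, and call these variables \emph{pinned}. With probability at least $1-n^{-10}$ all degrees are at most $\ln^2n$, and then the event on which we condition has measure $e^{-o(\sqrt n)}$. So all $\mu_j$ are spread with probability at least $1-2n^{-10}$. The remaining outcomes contribute $o(1)$ to each estimate below.

Let $v=x_{j+1}$, let $h$ be the field of $v$ under $\mu_j$, and set
\[
M_j=\E h^4,\qquad I_j=\E\big|m(\mu_j(\,\cdot\mid v))-m(\mu_j(\,\cdot\mid\neg v))\big|^2.
\]
By symmetry, any other unpinned literal gives the same values. In particular, $\E\Delta(\mu_j)\le I_j$.

Condition on the clauses that avoid $v$. Let $\cC^+$ be the set of $(k-1)$-clauses left over when $v$ is set to true, and $\cC^-$ the set left over when it is set to false. These are independent Poisson processes with the same intensity, of mass $d/2$. On the variables other than $v$, the two conditional measures and their partition functions are the same functions of $\cC^+$ and of $\cC^-$. Each of the measures is distributed as $\mu_{j+1}$. Below, $C=l_1\vee\dots\vee l_{k-1}$, and $X$ is the cost of $C$ under the conditional measure to which it is added.

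\smallskip\noindent\emph{The fourth moment.}
The field $h$ has conditional mean $0$, and adding $C$ to $\cC^+$ or $\cC^-$ changes it by $\pm X$. So \eqref{eqPoin} gives, conditionally, $\E h^2\le d\,\E X^2$ and
\[
\Var(h^2)\le d\,\E(2|h|X+X^2)^2\le\tfrac12\E h^4+(32d^2+2d)\E X^4.
\]
Therefore $M_j=O(k^24^k)\E X^4$. To bound $\E X^4$ we use \eqref{eqCost} and Lemma~\ref{lemSpread}. If all literals are heavy, we apply the second bound in \eqref{eqCost} to an unpinned literal among $l_1,l_2$. The case that both are pinned contributes $O(\beta^4n^{-2}\ln^4n)=o(1)$. Thus
\[
\E X^4\le O(4^{-k})+O((4\varrho)^{k-3})M_{j+1},\qquad\text{and so}\qquad M_j\le O(k^2)+M_{j+1}/2.
\]
As $|h|$ is at most $\beta$ times the degree of $v$, every $M_j$ is $O(\beta^4)$. Iterating gives $M_0=O(k^2)$.

\smallskip\noindent\emph{The correlations.}
Write $\mu=\mu_{j+1}$ and $m=m(\mu)$. Adding $C$ turns $\mu$ into a convex combination of $\mu$ and $\mu(\,\cdot\mid C)$. Apply \eqref{eqPoin} to each coordinate other than $v$. We get $I_j\le d\,\E Y^2+o(1)$, where $Y=|m(\mu(\,\cdot\mid C))-m|$ if $C$ has no pinned variable, and $Y=0$ otherwise.

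If some literal of $C$ is not heavy, then $Y\le4|\Cov_\mu(\tau,\one_{F_{k-1}})|$. By Lemma~\ref{lemSpread}, this case contributes at most $O(k4^{-k})I_{j+1}+o(1)$ to $\E Y^2$.

If all literals are heavy, we split the event $C$ according to its first true literal. Let $\mu^i=\mu(\,\cdot\mid l_i)$. Since $\mu(l_i)\le\mu(C)$,
\[
Y=\Big|\sum_{i<k}\frac{\mu(l_i)}{\mu(C)}\,\mu^i\big((\tau-m)\one_{F_{i-1}}\big)\Big|\le\sum_{i<k}\Big(|\Cov_{\mu^i}(\tau,\one_{F_{i-1}})|+\mu^i(F_{i-1})\,|m(\mu^i)-m|\Big).
\]
Square this and use Cauchy--Schwarz. The $i$th term does not involve $l_{i+1},\dots,l_{k-1}$, and these are all heavy with probability at most $(4\varrho)^{k-1-i}\le4^{-(k-1-i)}$. Drop all conditions on $l_1,\dots,l_{i-1}$ and average over them by Lemma~\ref{lemSpread}. This is allowed because $\mu^i$ is distributed as $\mu_{j+2}$ up to symmetry. As $\E|m(\mu^i)-m|^2\le I_{j+1}$, this case contributes at most $2k^24^{2-k}(3kI_{j+2}+2I_{j+1})+o(1)$.

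Altogether, $I_j\le\frac12\max\{I_{j+1},I_{j+2}\}+o(1)$ uniformly in $j$. Since $I_j\le4$, iteration yields $I_0=o(1)$.
\end{proof}

\subsection{Overlaps}
One clause changes $\ln Z_\beta$ by at most $\beta$. The Chernoff bound for the number of clauses and Azuma's inequality therefore give
\begin{equation}\label{eqConc}
\PP\big[|\ln Z_\beta-\E\ln Z_\beta|>n^{0.9}\big]\le n^{-11}.
\end{equation}

\begin{lemma}\label{lemTame}
For large $n$, every $\alpha\le\bar\alpha$ is tame.
\end{lemma}
\begin{proof}
Let $f(\alpha)=n^{-1}\E\ln Z_\beta$ and $f_0(\alpha)=\ln2-2^{-k}\alpha$. We first show that $\alpha$ is tame if $f(\alpha)\ge f_0(\alpha)-3\cdot2^{-k}$. The expected sum of $e^{-\beta H(\tau)-\beta H(\tau')}$ over the pairs with $R=1-2z$ is at most $\exp(n(2f_0(\alpha)+\psi(z))+o(n))$, where
\[
\psi(z)=\mathcal H(z)-\ln2+(\ln2-10\cdot2^{-k})(1-z)^k
\]
and $\mathcal H(z)\le z\ln(e/z)$ is the binary entropy. We check that $\psi(z)\le-8\cdot2^{-k}$ whenever $|1-2z|>\varrho$.
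\begin{itemize}
\item If $z\le k^{-3}$, then $1-(1-z)^k\ge(k-1/k)z$. Since $z\ln(e/z)-cz\le e^{-c}$ for all $c$, we get $\psi(z)\le(-9+o_k(1))2^{-k}$.
\item If $k^{-3}\le z\le k^{-1/2}$, then $\psi(z)\le4z\ln k-\frac13\min\{1,kz\}\le-k^{-2}/4$.
\item If $z\ge k^{-1/2}$, then $\psi(z)\le-(1-2z)^2/2+e^{-\sqrt k}\le-k^{-6}/4$.
\end{itemize}
By Markov's inequality and \eqref{eqConc}, $\mu_\Phi^{\otimes2}(|R|>\varrho)\le\exp(-2^{-k}n+o(n))$ with probability at least $1-n^{-10}$, as claimed.

Next, $-f'(\alpha)$ is the expected cost of a random $k$-clause under $\mu_\Phi$. If $\alpha$ is tame, then \eqref{eqCost} and Lemmas~\ref{lemSpread} and~\ref{lemRS} give
\[
-f'(\alpha)\le2^{-k}+2.2\cdot4^{-k}+O(k)(4\varrho)^{k-1}+o(1)\le2^{-k}+3\cdot4^{-k}.
\]
We have $f(0)=f_0(0)$. Suppose that $f_0-f$ first reaches $3\cdot2^{-k}$ at some $\alpha\le\bar\alpha$. Then all smaller densities are tame, so $f_0(\alpha)-f(\alpha)\le3\cdot4^{-k}\alpha<3\cdot2^{-k}$, a contradiction.
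\end{proof}

\subsection{Completing the proof}
The conclusions of Lemma~\ref{lemRS} now hold for all $\alpha\le\bar\alpha$.

\smallskip\noindent\emph{Part (1).}
Concentration is \eqref{eqConc}. The cost $X$ of a random $k$-clause has a bounded fourth moment, by \eqref{eqCost}. So the Mecke formula for Poisson processes gives
\[
\E\mu_\Phi(H)\le\alpha n\,\E e^{X-\beta}\le\alpha n\big(e^{-\beta/2}+\PP[X>\beta/2]\big)=O(n\beta^{-4})=o(1).
\]
Hence $Z/Z_\beta=\mu_\Phi(H=0)\to1$ in probability.

\smallskip\noindent\emph{Part (4).}
For any function $|g|\le1$ we have $|\Cov_\mu(\tau,g)|^2=\mu^{\otimes2}(\dot R\,g(\tau)g(\tau'))\le\Delta(\mu)^{1/2}$. By induction, the joint law under $\mu_{\Phi-x_1}$ of any fixed number of random literals is thus within $o(1)$ of the product of its marginals, in probability.

Let $\hat S,\hat S'$ be the two sums in \eqref{eqBP} for $l=x_1$, with $h_{\Phi-x_1}$ in place of $h^{(t)}_{\Phi-x_1}$. They have bounded fourth moments, since $u\le\ln2+|h_1|$. Define $G,G'\ge0$ by
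\[
e^{-G}=\frac{Z_\beta(\Phi)\mu_\Phi(\neg x_1)}{Z_\beta(\Phi-x_1)},\qquad e^{-G'}=\frac{Z_\beta(\Phi)\mu_\Phi(x_1)}{Z_\beta(\Phi-x_1)}.
\]
These are the means under $\mu_{\Phi-x_1}$ of the weights of $\cC^-$ and of $\cC^+$. So $G-\hat S\to0$ and $G'-\hat S'\to0$ in probability.

Further, $h_\Phi(x_1)=G-G'$. With probability $e^{-d/2}$, independently of $G$, the set $\cC^+$ is empty and so $G'=0$. Hence $G$ has a bounded fourth moment, and so does $G'$. The convergence therefore holds in $L^2$ as well. Since $Z_\beta(\Phi)/Z_\beta(\Phi-x_1)=e^{-G}+e^{-G'}$, part (4) follows once we know that the empirical law of the fields of all literals approaches $\pi$. We prove this next.

\smallskip\noindent\emph{Part (2).}
Bounded neighbourhoods of two given variables are asymptotically independent Galton--Watson trees. So the empirical law of $h^{(t)}_\Phi$ over all literals approaches $\BP^t(\delta_0)\in\cP$ in probability. In particular, w.h.p.\ the averages of $s(h^{(t)}_\Phi(l))^2$ and of $s(h_\Phi(l))^2$ are both at most $0.27$; the second one equals $(1+|m(\mu_\Phi)|^2)/4$. Also, $|h^{(t)}_\Phi(x_1)|$ is at most the number of paths of length up to $2t$ from $x_1$ in the incidence graph, so it has bounded moments.

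Let $e_t$ be the supremum of $\limsup_n\E(h_\Phi(x_1)-h_\Phi^{(t)}(x_1))^2$ over all admissible sequences $\alpha,\beta$. Then $e_0=O(k)$. Given $\Phi-x_1$, the variable $\hat S-\hat S'-h^{(t+1)}_\Phi(x_1)$ is the difference of two independent, identically distributed compound Poisson sums. Its second moment is therefore $d$ times the mean squared difference between the values of $u$ at the true and at the approximate fields of $k-1$ random literals. Change the arguments one at a time and use $u'\le p$. This gives
\[
e_{t+1}\le k2^k\cdot k^2\cdot0.27^{k-2}e_t\le e_t/2,
\]
which proves (2). By Lemma~\ref{lemLip} it also shows that the empirical law of $h_\Phi$ approaches $\pi$.

\smallskip\noindent\emph{Part (3).}
By part (1) we may draw $\sigma$ from $\mu_\Phi$. For $g\in\cB$, the integral $\int g\dd\cL(V)$ is an affine function of $\sigma$ with coefficients of size at most $1/n$. Given $\Phi$, its variance is thus at most $\Delta(\mu_\Phi)^{1/2}$. Its mean is $n^{-1}\sum_ls(h_\Phi(l))g(h_\Phi(l))$, which approaches $\int2sg\dd\pi=\int g\dd\hat\pi$.\qed

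\end{document}
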